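# Generic divergence of all Poincaré–Dulac normal forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a nonzero diagonalizable linear part. We prove that a generic analytic vector field with this linear part has a convergent Poincaré–Dulac normal form if and only if the eigenvalues satisfy at most one independent linear relation with nonnegative integer coefficients. The conjugacy is allowed to diverge, and no small divisors are used. In particular, a generic analytic Hopf-zero singularity is not formally conjugate to any analytic vector field invariant under the rotations generated by its linear part.

## 1. Introduction

Let 𝕂 = ℝ or ℂ. Let X = Az + O(|z|²) be an analytic vector field on (𝕂ⁿ,0), where A ≠ 0 is diagonalizable over ℂ with eigenvalues λ = (λ₁,…,λₙ). A *normal form* of X is a formal vector field that is formally conjugate to X over 𝕂 and commutes with its own linear part.

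Normal forms always exist, but they are in general far from unique. We ask whether at least one of them converges. Put

$$M=\{k\in\mathbb N^n:\langle\lambda,k\rangle=0\},\qquad r=\dim\operatorname{span}_{\mathbb R}M .$$

Let 𝔅 be the affine Banach space of fields Az + O(|z|²) that are bounded and holomorphic on a fixed ball about 0 in ℂⁿ, and real on ℝⁿ if 𝕂 = ℝ. A formal field is *Gevrey-σ* if its coefficients of degree j are bounded by $B^j j!^\sigma$ for some B.

**Theorem.**

**(a)** If r ≥ 2, there are σ = σ(A) > 0 and a residual subset of 𝔅 whose elements have no Gevrey-σ normal form. In particular, all their normal forms diverge.

**(b)** If r ≤ 1, every X in an open dense subset of 𝔅 has a polynomial normal form.

Part (a) is the new result. It covers Hopf-zero singularities (0,±i), double Hopf singularities (±iω₁,±iω₂) with arbitrary frequencies, the spectrum (0,0,1), and saddles such as (1,2,−3). Part (b) belongs to Ichikawa's theory of finite determinacy [Ic], and we include a short proof. We do not treat non-diagonalizable A, and the proof gives no explicit example.

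### Previous results

The classical theory, culminating in Bruno's work [Br], concerns convergence of the normalizing *transformation*. See [RW, MP] for recent accounts. Divergence of the transformation does not exclude a convergent normal form. Neither does divergence of one particular normal form, as proved for instance in [CS].

For the Birkhoff normal form of a nonresonant Hamiltonian, Pérez-Marco [PM] proved that it either always converges or generically diverges. Gong [Go] gave divergent examples. Krikorian [Kr] proved generic divergence in the elliptic case, and Fayad [Fa] gave explicit examples. These results concern a uniquely determined series and allow only symplectic conjugacies.

The closest results about *all* normal forms are two constructions for maps:

- Gong and Stolovitch [GS] found a reversible map of (ℂ⁶,0) all of whose Poincaré–Dulac normal forms diverge. They use specially chosen small divisors.
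- Ribón [Ri] found unipotent diffeomorphisms that are not formally conjugate to the time-one map of any analytic vector field.

To my knowledge, neither the genericity in (a) nor a single Hopf-zero example was known.

### Method

Our treatment of the homological operator resembles that of Gazor and Mokhtari [GM], who build on Baider and Sanders [BS]. They discard the linear part and work in the Lie algebra of classical normal forms, graded so that one monomial term leads. The homological operator becomes triangular, its cokernel is governed by Pochhammer products, and generic coefficients keep the pivots nonzero.

They use this structure to decide which terms can be removed. We use a similar structure to estimate a *determinant*. The space of formal classes of K-jets carries a natural volume form. On the scale $e^{O(K^r)}$, convergent normal forms fill a bounded volume. The map sending an analytic field to its class has a Jacobian that is larger by a factor $K^{cK^r}$. The use of polynomial extrapolation in divergence problems comes from [Il, PM].

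## 2. Set-up

Until Section 6 we assume r ≥ 2. Constants never depend on the jet order K, which is large.

### 2.1 Monomials

Choose coordinates in which the linear part is S = Σλᵢzᵢ∂ᵢ. If 𝕂 = ℝ, we choose them to be permuted by complex conjugation. Write $\theta_c=\sum c_iz_i\partial_i$. Then

$$[z^\gamma\theta_a,z^k\theta_c]=z^{\gamma+k}\big(\langle a,k\rangle\theta_c-\langle c,\gamma\rangle\theta_a\big).\tag{1}$$

The field $z^k\theta_c$ has *exponent* k and *degree* |k| = Σkᵢ. It is holomorphic in two cases:

- k ∈ ℕⁿ (*logarithmic* monomials);
- kᵢ = −1 for one i, the other entries are nonnegative, and c ∈ ℂeᵢ (*non-logarithmic* monomials).

It is *resonant* if ⟨λ,k⟩ = 0. A field is *nonresonant* if it has no resonant terms. We declare the monomials $z^l\partial_i$ orthonormal and give quotients and exterior powers the induced norms.

Let J be the union of the supports of the elements of M. Some element of M is positive on all of J, so $\Lambda=\mathbb Z^J\cap\lambda^\perp$ has rank r.

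Resonant fields are tangent to ℂ^J. Indeed, suppose λᵢ = ⟨λ,l⟩ with l ∈ ℕ^J. Choose α ∈ M with α ≥ l. Then α − l + eᵢ ∈ M, so i ∈ J.

Let V be the Lie algebra of resonant fields on ℂ^J of degree ≥ 1, modulo degree > K. We also view its elements as polynomial fields on ℂⁿ. Their exponents lie in Λ, so

$$\dim V_j=O(j^{r-1}),\qquad D:=\dim V=O(K^r).$$

Let G = exp(ad V). We write $V_{\mathbb K}$ and $G_{\mathbb K}$ for the 𝕂-points. Let Π denote the operation of taking the resonant part, restricting to ℂ^J and truncating.

There is a unique nonresonant formal field h, with terms of degree ≥ 1, such that exp(ad h)X − S is resonant. Put

$$\nu(X)=\Pi\big(\exp(\operatorname{ad}h)X-S\big)\in V_{\mathbb K}.$$

Give each Taylor coefficient of degree j the weight j. Then ν is a weighted homogeneous polynomial map of the coefficients of degrees 1,…,K, and ν(S+Y) = Y for Y ∈ V.

After a linear change, any normal form of X is conjugate to X by a map tangent to the identity. By uniqueness of the Jordan decomposition, such a conjugacy between two normal forms fixes S. It is therefore the exponential of a resonant field. Hence every X with a Gevrey-σ normal form belongs, for some B ∈ ℕ, to

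$$\mathcal E_B=\{X\in\mathfrak B:\ \text{for every }K,\ G_{\mathbb K}\,\nu(X)\text{ contains some }Y\text{ with }\|Y_j\|\le B^jj!^\sigma\text{ for all }j\le K\}.$$

### 2.2 An invariant volume form

Let 𝔷(Y) be the centralizer of Y in V. Let gr 𝔷(Y) be the span of the lowest-degree parts of its elements. This space is constant along G-orbits and varies algebraically on a Zariski-open set.

Call a graded subspace 𝔥 ⊂ V *admissible* if it is complementary to gr 𝔷(Y) for all Y in a nonempty Zariski-open set U. Admissible subspaces exist, and we may take U to be G-invariant.

Let $h_1,\dots,h_\rho$ be a homogeneous basis of 𝔥, and put m = D − ρ. Define

$$\Xi(Y)=[h_1,Y]\wedge\dots\wedge[h_\rho,Y],\qquad \|\Xi\|_\infty=\max_{\|Y\|\le1}\|\Xi(Y)\|,$$

$$\Omega_Y(v_1,\dots,v_m)=\det\big([h_1,Y],\dots,[h_\rho,Y],v_1,\dots,v_m\big).$$

The number m is the least dimension of a centralizer. Take α ∈ M∖{0} and a vector a with ℚ-independent entries. By (1), $\operatorname{ad}(z^\alpha\theta_a)$ is injective on each exponent k ≠ α with |k| ≤ K − |α|. Therefore

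$$m=O(K^{r-1}).$$

The degrees of the hᵢ are those of a basis of V with m of them omitted. Let W ≤ mK be the sum of the omitted degrees. The polynomial m-form Ω is weighted homogeneous of weight W.

**Lemma 1.** Ω is G-invariant and vanishes whenever one argument is tangent to a G-orbit.

*Proof.* Let Y ∈ U. Modulo 𝔷(Y), every element of V of order ≥ j is congruent to an element of 𝔥 of order ≥ j. So the [hᵢ,Y] form a basis of the tangent space [V,Y].

For g ∈ G, the element ghᵢ is congruent modulo 𝔷(gY) to hᵢ plus elements of 𝔥 of higher degree. Hence gΞ(Y) = Ξ(gY). Since det g = 1, both claims hold on U, and so everywhere. ∎

### 2.3 Reduction to two estimates

For Y ∈ V, let $T_Y$ be the inverse of ad(S+Y) on nonresonant formal fields. Fix a constant B₀. A *test* consists of

- elements $Y,R_1,\dots,R_q\in V$, and
- nonresonant complex fields $P,Q_1,\dots,Q_q$ with terms of degrees in [1,K],

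such that the coefficients of Y and P are bounded by B₀ and $\|Q_i\|,\|R_i\|\le B_0^K$. Its *columns* are

$$\Gamma_i=\Pi[T_YP,Q_i]+R_i\in V .$$

**Proposition 2.** Suppose $\mathcal E_B$ is dense in some ball of 𝔅. Then, uniformly over admissible 𝔥 and tests,

$$\|\Xi(Y)\wedge\Gamma_1\wedge\dots\wedge\Gamma_q\|\le e^{O(K^r)}K^{\sigma mK}\|\Xi\|_\infty .$$

**Proposition 3.** There are c₁, B₀ > 0, depending only on A, such that for infinitely many K some admissible 𝔥 and some test satisfy

$$\|\Xi(Y)\wedge\Gamma_1\wedge\dots\wedge\Gamma_q\|\ge K^{c_1K^r}\|\Xi\|_\infty .$$

*Proof of Theorem (a).* Choose σ > 0 with σmK ≤ c₁K^r/2 for all large K. The two propositions show that each $\mathcal E_B$ is nowhere dense. ∎

## 3. Proof of Proposition 2

**Lemma 4 (second variation).** Along $X_\varepsilon=S+Y+\varepsilon P$ we have $\nu(X_\varepsilon)=Y+O(\varepsilon)$ and

$$d\nu_{X_\varepsilon}(Q_i+\varepsilon R_i)\in\varepsilon\big(\Gamma_i+[V,Y]\big)+O(\varepsilon^2).$$

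*Proof.* Write Z = S+Y, T = T_Y and Q = Qᵢ. The field Z + εP + tQ is normalized by h = εTP + tTQ + εt h′ + …. The first-order terms cancel. The coefficient of εt in the normal form is

$$[h',Z]+\tfrac12\big([TP,Q]+[TQ,P]\big).$$

The term [h′,Z] is nonresonant, and [Z,[TP,TQ]] = [TP,Q] − [TQ,P]. Applying Π therefore gives Π[TP,Q] − ½[Y,Π[TP,TQ]]. Finally, $d\nu_Z(R_i)=R_i$. ∎

**Lemma 5 (extrapolation).** Let p be a polynomial of weighted degree ≤ W in any number of variables, with integer weights wᵢ ≥ 1. Let 0 < κ < 1, and let x, x′ be complex points with $|x_i'-x_i|\le\kappa^{-w_i}$. Then

$$|p(x')|\le C(\kappa)^W\max\{|p(x+\xi)|:\ \xi\text{ real},\ |\xi_i|\le\kappa^{w_i}\}.$$

*Proof.* Write x′ − x = ξ′ + √−1 ξ″ with ξ′, ξ″ real. The polynomial

$$(t,t')\mapsto p\big((x_i+t^{w_i}(\xi_i'+t'\xi_i''))_i\big)$$

has degree ≤ W in each variable. For real |t| ≤ κ²/2 and |t′| ≤ 1 it is bounded by the stated maximum. Apply Bernstein's growth inequality in each variable to reach (1,√−1). ∎

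Put f = dim_ℝ 𝕂.

**Lemma 6 (volume).** Let $F:\mathbb K^m\to V_{\mathbb K}$ be a polynomial map whose component in $V_j$ has degree ≤ j. Write F\*Ω = p dt. Let Σ be the set of t such that F(t) ∈ U and $G_{\mathbb K}F(t)$ meets the closed unit ball. Then, with an absolute constant C,

$$\int_\Sigma|p|^f\le\big(C^DK^m\|\Xi\|_\infty\big)^f .$$

*Proof.* We treat 𝕂 = ℝ. For 𝕂 = ℂ, apply the same argument to the underlying real Lie algebra and the form $\Omega\wedge\overline\Omega$. Remove the zeros of p from Σ. The sets below are semialgebraic, and we use their standard properties [BCR].

*A cross-section.* Orbits of a unipotent linear group are closed submanifolds [CG, §3.1]. On a fixed submanifold, the function ‖y−y₀‖² is Morse for almost every y₀, by Sard's theorem. By Fubini we can fix y₀ with ‖y₀‖ ≤ 1 such that this function is Morse on the orbit of F(t) for almost every t ∈ Σ.

Let 𝒩 be the set of real y ∈ U with ‖y‖ < 4 that are nondegenerate critical points of this function on their own orbit. For almost every t ∈ Σ, a point of the orbit of F(t) nearest to y₀ lies in 𝒩.

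By nondegeneracy, 𝒩 is an m-dimensional manifold. It is open in the variety

$$\{y:\ ([h,y],\,y-y_0)=0\ \text{ for all }h\in V_{\mathbb R}\},$$

which is defined by *quadratic* equations.

A variety in ℝ^D defined by equations of degree ≤ 2 has at most 3^D connected components [Mi]. So each fibre of a coordinate projection 𝒩 → ℝ^m contains at most 3^D regular points. Sum the area formula over the at most 2^D projections. The coefficients of Ω on 𝒩 are bounded by $4^D\|\Xi\|_\infty$, so

$$\int_{\mathcal N}|\Omega|\le C^D\|\Xi\|_\infty .\tag{2}$$

*Multiplicity.* Fix y ∈ 𝒩. We claim that at most K^m points t ∈ Σ have F(t) in the orbit of y.

Choose a real homogeneous basis $h_1',\dots,h_\rho'$ of a complement of gr 𝔷(y). Its degrees dᵢ are those of the hᵢ. Solving degree by degree, each element of $G_{\mathbb R}$ is represented as exp(ad Σηᵢhᵢ′) exp(ad h″) with h″ ∈ 𝔷(y), and the ηᵢ are global coordinates on the orbit. Since p(t) ≠ 0, each such t gives a nonsingular solution of the square system

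$$\exp\Big(\operatorname{ad}\sum\eta_ih_i'\Big)y=F(t).$$

Substitute $\eta_i=\eta_i^0+\zeta_i^{d_i}$ with generic constants $\eta_i^0$. Each solution gives ∏dᵢ nonsingular complex solutions (ζ,t). The equations in $V_j$ have degree ≤ j. By Bézout's theorem, the number of points t is at most the product of the m omitted degrees, hence at most K^m.

*Conclusion.* Choose semialgebraically $g(t)\in G_{\mathbb R}$ with y(t) = g(t)F(t) ∈ 𝒩, for almost every t ∈ Σ. This choice is smooth off a null set, and y\*Ω = F\*Ω by Lemma 1. The area formula, the multiplicity bound and (2) finish the proof. ∎

*Proof of Proposition 2.* Use the Taylor coefficients of degrees 1,…,K as coordinates xᵢ ∈ 𝕂, of weights wᵢ. If 𝕂 = ℝ, take real and imaginary parts of conjugate pairs.

Let x⁰ be the jet of the centre of the ball. For a small κ > 0 independent of K, every point of the box centred at x⁰ with half-sides $\kappa^{w_i}$ is the jet of a field in the ball.

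Put $\Delta_0=2BK^\sigma$, and let δ be the automorphism of V acting on $V_j$ by $\Delta_0^{-j}$. If $X\in\mathcal E_B$, the orbit of δν(X) meets the unit ball. The jets with this property form a semialgebraic set whose closure contains the box. So almost every point of the box has this property. Since ν is onto, almost every point also satisfies δν(x) ∈ U.

Write $\nu^*\Omega=\sum_{|I|=m}p_I\,dx_I$. Each $p_I$ has weighted degree ≤ W. Fix I, freeze the coordinates outside I, and apply Lemma 6 to F = δν. For almost every resulting slice of the box,

$$\int_{\rm slice}|p_I|^f\le\big(C^DK^m\Delta_0^W\|\Xi\|_\infty\big)^f .$$

The slice has volume at least $\kappa^{fmK}$. On an interval, the maximum modulus of a polynomial of degree ℓ is at most (ℓ+1)² times its mean modulus, as its Legendre expansion shows. Apply this to $p_I^f$ in each of the fm real variables. Since D, W and mK are O(K^r), we obtain

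$$|p_I|\le e^{O(K^r)}K^{\sigma mK}\|\Xi\|_\infty\tag{3}$$

on almost every slice, and by continuity on the whole box. By Lemma 5, (3) also holds at the complex jets S+Y+εP with |ε| = 1.

We may assume q ≤ m. Choose unit vectors $v_{q+1},\dots,v_m\in V$ such that

$$|\Omega_Y(\Gamma_1,\dots,\Gamma_q,v_{q+1},\dots,v_m)|=\|\Xi(Y)\wedge\Gamma_1\wedge\dots\wedge\Gamma_q\|.$$

By Lemmas 1 and 4, this value of Ω is the coefficient of ε^q in the polynomial

$$(\nu^*\Omega)_{S+Y+\varepsilon P}\,(Q_1+\varepsilon R_1,\dots,Q_q+\varepsilon R_q,v_{q+1},\dots,v_m).$$

Each of the m arguments has ℓ¹-norm $e^{O(K)}$. Now (3) and Cauchy's estimate prove the proposition. ∎

## 4. Proof of Proposition 3 when A is singular

We first record two estimates that are also used in Section 5. Since $\sum_{j\le K}j^{r-1}\log(K/j)=O(K^r)$, any subset of a homogeneous basis of V satisfies

$$\prod_h\frac{\deg h}{K}\ge e^{-O(K^r)}.\tag{4}$$

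**Lemma 7.** Let 𝒜 be a ball in a positive-dimensional affine subspace of ℂ^J. Let Λ₀ be the space of $k\in\Lambda_{\mathbb R}$ such that ⟨a,k⟩ = 0 for all a ∈ 𝒜. For any list $k^1,\dots,k^p\in\Lambda\setminus\Lambda_0$ there is a ∈ 𝒜 with

$$\prod_i|\langle a,k^i\rangle|\ge C^{-p}\prod_i\operatorname{dist}(k^i,\Lambda_0),$$

and with ⟨a,k⟩ ≠ 0 for all k ∈ Λ∖Λ₀. The constant C does not depend on the list.

*Proof.* By homogeneity and compactness, the mean of log|⟨a,k⟩| over 𝒜 is at least log dist(k,Λ₀) − C. Sum over the list. The last condition removes only a null set. ∎

Assume now that λ₁ = 0. This includes the Hopf-zero case. The elements of M with k₁ = 0 span a space of dimension r−1. Choose independent such elements $\beta^1=\beta,\beta^2,\dots,\beta^{r-1}$, with |β| ≥ 2.

Fix j with λⱼ ≠ 0. Since β is not a multiple of eⱼ, there is an index i₀ ∉ {1,j} with $\beta_{i_0}>0$. Put

$$u=z_1,\qquad v=z^\beta,\qquad b=e_{i_0},\qquad Y=u\theta_a+v\theta_b .$$

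Here a lies in a fixed ball of {a ∈ ℂ^J : a₁ = 1, aⱼ = 0}. For this ball, Λ₀ = 0.

**The homological operator.** At logarithmic exponents, use the directions a and eᵢ (i ∈ J∖{1}) as a basis. This change of basis alters exterior norms by factors $e^{O(K^r)}$. Order the basis of V by degree, then by exponent, with the direction a first. The *pivot* of a vector is its first nonzero term in this order.

Let 𝔥 be spanned by all basis vectors of degree < K except uθₐ. By (1), the pivots are as follows.

| h | pivot of [Y,h] |
|---|---|
| $z^k\theta_a$ | $\langle a,k-e_1\rangle\,uz^k\theta_a$ |
| $z^k\theta_{e_i}$, i ≠ 1 | $\langle a,k\rangle\,uz^k\theta_{e_i}$ |
| $z^k\theta_{e_1}$, k₁ = −1 | $\langle a,k-e_1\rangle\,uz^k\theta_a$ |

They occupy distinct positions. By Lemma 7 and (4), we can choose a so that the product of their coefficients has modulus at least $K^\rho e^{-O(K^r)}$.

In particular Ξ(Y) ≠ 0. It follows that 𝔷(Y′) = ℂY′ + V_K, both for generic Y′ and for Y′ = Y. So 𝔥 is admissible and [𝔥,Y] = [V,Y]. Hadamard's inequality gives $\|\Xi\|_\infty\le(CK)^\rho$.

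**The Euler series.** Let $E(x)=\sum_{t\ge0}t!\,x^t$. Define

$$(p,c)=(e_1-e_j,\ e_j)\ \text{ if }\beta_j=0,\qquad (p,c)=(e_1+e_j,\ \lambda)\ \text{ if }\beta_j>0 .$$

Put $P_0=z^p\theta_c$ and μ = ⟨λ,p⟩ ≠ 0. We have c₁ = ⟨c,β⟩ = ⟨b,p⟩ = 0, where c₁ here denotes the first entry of c. Also ⟨a,p⟩ = 1. So (1) gives

$$[S+Y,u^tP_0]=\big(\mu u^t+(t+1)u^{t+1}\big)P_0 .$$

For P = uP₀ it follows that $T_YP=(1-E(-u/\mu))P_0$.

Let N = ⌊εK⌋ with ε > 0 small and fixed. Consider the Padé denominator

$$g(x)=\sum_{i=0}^N(-1)^{N-i}\binom Ni\frac{x^{N-i}}{i!}.$$

The coefficient of $x^{N+t}$ in gE is the N-th finite difference of the polynomial (i+1)⋯(i+t) in i. Hence

$$gE=g_0+N!\,x^{2N}+O(x^{2N+1}),\qquad\deg g_0<N .$$

The coefficients of g and g₀ are bounded by 2^N.

**The columns.** For each of the $N^{r-1}$ exponents $k=\sum n_i\beta^i$ with 2 ≤ nᵢ ≤ N+1, put

$$k'=k+e_1-p\in\mathbb N^n,\qquad \chi=\langle c,k'\rangle,$$

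$$Q_k=g(-u/\mu)\,z^{k'}\theta_b,\qquad R_k=\chi\,(g_0-g)(-u/\mu)\,uz^k\theta_b .$$

Here χ equals kⱼ+1 or −λⱼ, so it is bounded away from 0. These data form a test. By (1), its columns are

$$\Gamma_k=-\chi\big(N!\,\mu^{-2N}u^{2N+1}+O(u^{2N+2})\big)z^k\theta_b .$$

For γ ∈ M∖{0} we have

$$[Y,z^\gamma\theta_b]=\big(\langle a,\gamma\rangle u+\langle b,\gamma-\beta\rangle v\big)z^\gamma\theta_b .$$

Therefore, modulo [V,Y],

$$u^\ell z^k\theta_b\equiv\prod_{t=0}^{\ell-1}\frac{-\langle b,k+(t-1)\beta\rangle}{\langle a,k+(\ell-1-t)e_1+t\beta\rangle}\;v^\ell z^k\theta_b .$$

The product has modulus at least $\ell!/(CK)^\ell$. So $\Gamma_k$ is congruent to a vector whose pivot is at $v^{2N+1}z^k\theta_b$, with coefficient of modulus at least $N!\,e^{-O(K)}$.

For small ε these positions have degree ≤ K. They are distinct from each other. They also differ from those in the table, because they have direction b and no factor u. By triangularity,

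$$\Big\|\Xi(Y)\wedge\bigwedge_k\Gamma_k\Big\|\ge K^\rho e^{-O(K^r)}(N!)^{N^{r-1}}\ge K^{\varepsilon^rK^r/2}\|\Xi\|_\infty$$

for large K. ∎

## 5. Proof of Proposition 3 when A is invertible

The lowest resonant terms may now be non-logarithmic, so an explicit triangular field Y₀ need not have an orbit of generic dimension. We compensate by constructing columns that span almost all of its cokernel. A convexity argument then transfers the growth to a nearby generic field.

Assume 1 ∈ J, and let H = {c ∈ ℂ^J : ⟨c,e₁⟩ = 0}. Note that |J| ≥ r+1 ≥ 3.

The fields $z^kS$ with k ∈ M∖{0} span an ideal of V. Let $\bar V$ be the quotient. We give it the norm in which the following *basis vectors* are orthonormal: the $z^k\theta_{e_i}$ with k ∈ M∖{0} and i ∈ J∖{1}, and the non-logarithmic monomials. The projection $V\to\bar V$ has bounded norm.

The monoid M contains r independent elements of equal degree. We restrict K to multiples of that degree. Since ad Y kills $\bar V_K$, there is c₀ > 0 such that

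$$\dim\bar V/[Y,\bar V]\ge\dim\bar V_K\ge c_0K^{r-1}\quad\text{for every }Y.\tag{5}$$

Let L be a large fixed integer, to be specified below, and put

$$N=\Big\lfloor\frac{K}{L(L+2)}\Big\rfloor,\qquad N'=(L+2)N\le K/L .$$

In estimates that display L explicitly, the implied constants are independent of L.

### Step 1. The base field and the boundary strings

Fix α ∈ M positive on J. Let F be a facet of the cone $\{k\in\Lambda_{\mathbb R}:k\ge0\}$. Let $J_F\subset J$ be the set of coordinates vanishing on F. The *height* $\operatorname{ht}_F(k)=k_i/\alpha_i$ on $\Lambda_{\mathbb R}$ does not depend on the choice of $i\in J_F$. The sets $J_F$ are nonempty and pairwise disjoint.

Choose $\beta_F\in M$ in the relative interior of F. After taking multiples, all $\beta_F$ have the same degree d > |α|, and $(\beta_F)_i\ge\alpha_i$ for $i\in J\setminus J_F$. Put

$$u=z^\alpha,\qquad Y_0=u\theta_a+\sum_Fz^{\beta_F}\theta_b,\qquad a,b\in H,\quad\langle a,\alpha\rangle=1,\quad\langle b,\alpha\rangle=0 .$$

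The vectors a and b range over fixed balls. In Lemma 7 we have Λ₀ = 0 for a, and Λ₀ = ℝα for b.

An exponent k of V is a *boundary exponent* if $-1\le\operatorname{ht}_F(k)<1$ for some F. These include all non-logarithmic exponents and all k ∈ M with k − α ∉ M. Call such an exponent *deep* if

$$k_i\ge K/L\ \text{ for all }i\in J\setminus J_F,\qquad |k|\le(1-1/L)K .$$

A deep exponent determines its facet F. It has bounded height and norm at least K/L, so its distance from ℝα is at least a constant times K/L.

The boundary exponents at F lie on $O(K^{r-2})$ progressions $k+\mathbb Z\beta_F$. On each progression the deep exponents form an interval, and only O(K/L) exponents are not deep.

A *string* is a set $\{k+t\beta_F:0\le t<N'\}$ of deep logarithmic exponents at F whose starting point satisfies

$$|k|\bmod dN'\in[0,d).$$

The strings are disjoint, and there are $O(K^{r-1}/(LN))$ of them. They cover all but $O(K^{r-1}/L)$ of the logarithmic boundary exponents.

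### Step 2. The columns

For 1 ≤ l ≤ L put $f_l=uz_1^l$ and μₗ = lλ₁. Let $P=-\sum_lf_lS$.

For each string with starting point k, each c ∈ {eᵢ : i ∈ J∖{1}}, each l, and each j with N ≤ j < 2N, put

$$Q=f_l^{-1}u^jz^k\theta_c,\qquad \Gamma(Y,s)=\sum_{i\ge0}\Big(\frac{-s}{K\mu_l}\Big)^i(Y^if_l)\,Q\in\bar V .$$

The field Q is holomorphic because N > L. There are $O(K^{r-1})$ such columns. For |s| ≤ 1 and Y of bounded ℓ¹-norm, they have norm $e^{O(K)}$.

We have $T_Y(f_lS)=((\mu_l+Y)^{-1}f_l)S$, and $[wS,Q]=-\mu_lwQ-Q(w)S$ for every function w. Therefore

$$\Gamma(Y,K\zeta)\ \text{ is the class in }\bar V\text{ of }\ \Pi[T_{\zeta Y}P,Q].\tag{6}$$

Since $Y_0^if_l=i!\,u^if_l$, we also have

$$\Gamma(Y_0,1)=E(x_lu)\,u^jz^k\theta_c,\qquad x_l=-\frac1{K\mu_l}.$$

The coefficients of u^t for 2N ≤ t < N′ form the square matrix $((t-j)!\,x_l^{t-j})$, with columns indexed by (j,l). To compute its determinant Δ, write t = 2N+t′ and j = 2N−1−i. Then (t−j)! is (t′+1)! times a monic polynomial of degree i in t′. Column operations and the confluent Vandermonde formula give

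$$|\Delta|=\prod_{t'=1}^{LN}t'!\ \cdot\prod_{l=1}^L\prod_{i=0}^{N-1}i!\,|x_l|^{2i+1}\cdot\prod_{l<l'}|x_l-x_{l'}|^{N^2}.$$

The factorials contribute $N^{(L^2+L)N^2/2}e^{O(K^2)}$. The other factors contribute $K^{-(L^2+L)N^2/2}e^{O(K^2)}$. Hence

$$|\Delta|\ge e^{-O(K^2)}.\tag{7}$$

### Step 3. A large determinant

Let ℋ consist of the logarithmic basis vectors with k ≠ α and |k| ≤ K − |α|, together with the deep non-logarithmic ones. Put ρ₀ = #ℋ and $\Xi_0(Y)=\bigwedge_{h\in\mathcal H}[Y,h]$.

**Lemma 8.** One can choose a, b and $O(K^{r-1}/L)$ extra basis vectors with the following property. The vectors [Y,h] for h ∈ ℋ, the columns Γ(Y,1) and the extra vectors form a square matrix in $\bar V$, whose determinant Θ(Y) satisfies

$$|\Theta(Y_0)|\ge K^{\rho_0}e^{-O(K^r)}.$$

*Proof.* The logarithmic subspace contains the columns and is invariant under ad Y₀. We treat the quotient by it and the subspace itself separately.

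*The quotient.* By (1), a deep non-logarithmic $z^k\theta_{e_i}$ at F is mapped to $\langle b,k\rangle z^{k+\beta_F}\theta_{e_i}$. These are multiples of distinct basis vectors. Take the remaining $O(K^{r-1}/L)$ non-logarithmic basis vectors as extra vectors.

*The logarithmic subspace.* For c ∈ H, formula (1) reads

$$[Y_0,z^\gamma\theta_c]=z^{\gamma+\alpha}\theta_{\mathsf A_\gamma c}+\sum_Fz^{\gamma+\beta_F}\theta_{\mathsf B_{\gamma,F}c},\tag{8}$$

where the endomorphisms of H have determinants

$$\det\mathsf A_\gamma=\langle a,\gamma\rangle^{|J|-2}\langle a,\gamma-\alpha\rangle,\qquad \det\mathsf B_{\gamma,F}=\langle b,\gamma\rangle^{|J|-2}\langle b,\gamma-\beta_F\rangle .$$

The first term of (8) has the lowest degree. So ℋ supplies a leading block $\mathsf A_\gamma$ at every logarithmic exponent other than α, 2α and the boundary exponents.

Fix a string at F starting at k. Take $u^tz^k\theta_c$ with 0 ≤ t < 2N as extra vectors. For each basis direction c, these vectors and the columns are obtained, by a linear change of determinant ±Δ, from vectors

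$$\big(u^t+O(u^{N'})\big)z^k\theta_c,\qquad0\le t<N'.\tag{9}$$

Modulo the vectors (8), we can replace a factor u by the factors $z^{\beta_{F'}}$, which raises the degree. Doing so t times turns $u^tz^k\theta_c$ into terms with exponents $k+\beta_{F_1}+\dots+\beta_{F_t}$, all of degree |k|+td.

If some Fᵢ ≠ F, that exponent has height ≥ 1 over F and is ≥ α in every coordinate. One more replacement then raises its degree again. The terms $O(u^{N'})$ reduce to degree at least |k|+N′d.

So (9) reduces to a vector whose lowest-degree part has the single exponent $k+t\beta_F$. Its leading block is a product of the t matrices

$$-\mathsf B_{\gamma,F}\mathsf A_\gamma^{-1},\qquad\gamma=k+(t-1-i)\alpha+i\beta_F,\quad0\le i<t.\tag{10}$$

Finally, take as extra vectors the basis vectors at α, at 2α, and at the logarithmic boundary exponents outside the strings. The total number of extra vectors is $O(K^{r-1}/L)$, and the matrix is now square and block triangular.

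Up to sign, Θ(Y₀) is the product of

- $O(K^{r-2})$ copies of Δ;
- ρ₀ linear factors in a or b, coming from ℋ;
- the determinants of the matrices (10).

The determinants of (10) contribute $O(K^r)$ linear factors in b to the numerator, each at an exponent whose distance from ℝα is comparable to K. They contribute equally many factors of size O(K) to the denominator. Choose a and b by Lemma 7. Then (4) and (7) give the claimed bound. ∎

### Step 4. Passing to a generic field

Fix any admissible 𝔥. Let τ ∈ (0,1) be a small constant, chosen last. From now on, constants are independent of τ unless they carry the subscript τ.

Apply Lemma 5 to a largest coefficient $\Omega_I$ of Ω. We obtain Y′ ∈ V with

$$\|Y_j'\|_{\ell^1}\le(\tau^3/2)^j,\qquad|\Omega_I(Y_0+Y')|\ge e^{-C_\tau K^r}\|\Xi\|_\infty .$$

For a polynomial p of degree ≤ ℓ, the mean of log|p| on the unit circle is at least log max|p| − ℓ log 2. Hence $|p|\ge8^{-\ell}\max|p|$ on at least two thirds of the circle.

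Apply this to $\Omega_I(Y_0+\zeta Y')$ and to Θ(Y₀+ζY′), both of degree O(K^r) in ζ. We find Y = Y₀ + ζY′ with |ζ| = 1 such that

$$\|\Xi(Y)\|\ge e^{-C'_\tau K^r}\|\Xi\|_\infty,\qquad|\Theta(Y)|\ge K^{\rho_0}e^{-O(K^r)}.\tag{11}$$

Each [Y,h] has norm O(K). The other $O(K^{r-1})$ vectors in Θ have norm $e^{O(K)}$. Hadamard's inequality and (11) therefore give the two-sided estimate

$$\|\Xi_0(Y)\|=K^{\rho_0}e^{O(K^r)}.\tag{12}$$

So the columns and the extra vectors form a basis of volume at least $e^{-O(K^r)}$ modulo the span of the [Y,h].

Let $\pi:\bar V\to\bar V/[Y,\bar V]$ be the projection. By Laplace expansion, some of these vectors project to a basis of volume at least $e^{-O(K^r)}$. Discard the extra vectors among them. Since they have norm 1, this does not decrease the volume. By (5), if L is large, $q\ge c_0K^{r-1}/2$ columns remain. For these put

$$\psi(s)=\pi\Gamma_1(Y,s)\wedge\dots\wedge\pi\Gamma_q(Y,s).$$

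This is a vector-valued polynomial in s, and

$$\|\psi(1)\|\ge e^{-C_1K^r}.\tag{13}$$

### Step 5. ψ is small near s = 0

We use exponential weights in the manner of Combes and Thomas [CT]. Let ℛ be the set of exponents k + jα, where k starts a string and N ≤ j < 2N. Put

$$\omega(\gamma)=\max\{0,\ N-\operatorname{dist}(\gamma,\mathcal R)\}.$$

This function is 1-Lipschitz. For a basis vector h, write ω(h) for its value at the exponent of h. Let 𝖶 multiply each basis vector h by $\tau^{\omega(h)}$.

The starting points of strings lie on O(K/(LN)) affine subspaces of dimension r−2, obtained by fixing a height and the degree. The support of ω lies within O(N) of these subspaces. Hence

$$\#\{h:\omega(h)>0\}=O\Big(\frac K{LN}\,N^2K^{r-2}\Big)=O\Big(\frac{NK^{r-1}}L\Big).\tag{14}$$

The support has degree at most (1−1/L)K + O(K/L²), which is less than K − |α| for large L. So the basis vectors outside ℋ with ω > 0 either have exponent α or are non-deep and non-logarithmic. Therefore

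$$\sum_{h\notin\mathcal H}\omega(h)=O\Big(\frac{NK^{r-1}}L\Big).\tag{15}$$

An exponent of degree j ≥ 1 has norm at most 3j. The bound on Y′ and the Lipschitz property give

$$\|\mathsf W[Y,h]\|\le CK\tau^{\omega(h)-3d}\ \text{ if }\omega(h)>0,\qquad \|\mathsf W[Y,h]\|\le CK\ \text{ if }\omega(h)=0 .$$

Now let $|s|=\tau^{3d}$. Each column starts at an exponent where ω = N. Each of the at most K applications of sY/(Kμₗ) multiplies its weighted ℓ¹-norm by at most a constant. Hence

$$\|\mathsf W\Gamma_i(Y,s)\|\le e^{O(K)}\tau^N .$$

On every exterior power, 𝖶⁻¹ has norm at most $\tau^{-\sum_h\omega(h)}$, where the sum runs over all basis vectors. Combining these bounds with (12), (14) and (15), we get

$$\|\psi(s)\|\le\frac{\|\Xi_0(Y)\wedge\Gamma_1(Y,s)\wedge\dots\wedge\Gamma_q(Y,s)\|}{\|\Xi_0(Y)\|}\le e^{O(K^r)}\,\tau^{\,qN-O(NK^{r-1}/L)}.$$

Fix L large enough for the earlier requirements and so that the last exponent is at least $c_0NK^{r-1}/4$. Since N is comparable to K, we can then fix τ so small that

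$$\max_{|s|=\tau^{3d}}\|\psi(s)\|\le e^{-(C_1+1)K^r}.\tag{16}$$

### Step 6. Three circles

The function $x\mapsto\log\max_{|s|=e^x}\|\psi(s)\|$ is convex. By (13) and (16), its slope for x ≥ 0 is at least $K^r/(3d\log(1/\tau))$. So there are c₂ > 0 and ζ′ with |ζ′| = 1 such that, for large K,

$$\|\psi(K\zeta')\|\ge K^{c_2K^r}.$$

Take the test with base field ζ′Y, the field P, the selected fields Qᵢ, and Rᵢ = 0. Let $\tilde\Gamma_i\in V$ be its columns. Since Ξ(Y) ≠ 0 and ρ is the largest orbit dimension, the factors of Ξ(ζ′Y) span [V,Y]. Also ‖Ξ(ζ′Y)‖ = ‖Ξ(Y)‖. By (6) and (11),

$$\|\Xi(\zeta'Y)\wedge\tilde\Gamma_1\wedge\dots\wedge\tilde\Gamma_q\|\ge C^{-q}\,\|\Xi(Y)\|\,\|\psi(K\zeta')\|\ge K^{c_2K^r/2}\|\Xi\|_\infty$$

for large K. This completes the proof of Proposition 3, and hence of Theorem (a). ∎

## 6. Proof of Theorem (b)

If r = 0, Dickson's lemma shows that there are finitely many resonant monomials. Every normal form is then polynomial.

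Let r = 1. Then M = ℕα for some α, and we put u = z^α. By Dickson's lemma, the resonant formal fields on ℂⁿ of order ≥ 1 form a finitely generated ℂ[[u]]-module. It is torsion-free, hence free.

Let S+Y be the normal form constructed in Section 2.1, before restriction and truncation. The coefficient of u² in Y(u) is a polynomial in a finite jet of X. It is nonzero at X = S + uΣzᵢ∂ᵢ. So Y(u) ≠ 0 on an open dense subset of 𝔅.

For such X, the operator Y(u)⁻¹ ad Y is a connection over ℂ((u)). By the cyclic vector lemma, the equation [Y,h] = R reduces to a scalar linear differential equation ℒy = φ, with bounded shifts of order. We have

$$\mathcal Lu^j=I(j)\,u^{j+j_0}+\text{higher terms}$$

for a nonzero polynomial I. Hence there is ℓ₀ such that every resonant R of sufficiently large order ℓ equals [Y,h] for some resonant h of order ≥ ℓ − ℓ₀. For real data, replace h by its real part.

The map exp(ad h) sends S+Y+R to S+Y+R′, where R′ has order ≥ 2ℓ − ℓ₀ > ℓ. Iterating shows that S+Y+R is formally conjugate to S+Y. Taking −R to be a sufficiently high tail of Y gives a polynomial normal form. ∎
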